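\documentclass[11pt]{article}

\usepackage{a4wide}
\usepackage{amsmath, amsthm, amssymb, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\NC}{\mathsf{NC}}
\newcommand{\RNC}{\mathsf{RNC}}
\newcommand{\QNC}{\text{\rm quasi-}\mathsf{NC}}
\newcommand{\PM}{\textup{\textsc{PM}}}
\newcommand{\SPM}{\textup{\textsc{Search-PM}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\symdiff}{\mathbin{\triangle}}
\DeclareMathOperator{\sgn}{sgn}

\title{A Short Proof that Bipartite Perfect Matching is in quasi-NC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of the theorem of Fenner, Gurjar, and Thierauf that perfect matchings in
bipartite graphs can be detected and constructed by uniform circuits of size~$n^{O(\log n)}$ and
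depth~$O(\log^2 n)$. The proof isolates alternating paths instead of eliminating cycles. In place
of the matching polytope or Hall's theorem, it needs only that a $2$-regular bipartite multigraph
splits into two perfect matchings.

Combined with Edmonds' polytope theorem, the same induction gives the same bounds for general graphs.
This improves the size~$n^{O(\log^2 n)}$ and depth~$O(\log^3 n)$ of Svensson and Tarnawski.
\end{abstract}


\section{Introduction}

Perfect matching is a standard test case for the role of randomness in parallel computation.
The decision problem~$\PM$ was placed in~$\RNC$ by Lov\'asz~\cite{Lov79}, and the construction
problem~$\SPM$ by Karp, Upfal, and Wigderson~\cite{KUW86} and by Mulmuley, Vazirani, and
Vazirani~\cite{MVV87}. The last of these algorithms draws small random edge weights. By the
Isolation Lemma, they are likely to leave just one perfect matching of least weight, which
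can then be read off from determinants.

Fenner, Gurjar, and Thierauf~\cite{FGT16} replaced the random weights by $n^{O(\log n)}$ explicit
candidates when the graph is bipartite. This puts both problems in~$\QNC^2$. Their proof studies
the subgraph formed by all minimum weight perfect matchings, and it rests on two structural
lemmas. The first, proved with the matching polytope, says that all cycles of this subgraph have
alternating weight zero. The second bounds the number of cycles whose length is within about twice
the girth. Rao, Shpilka, and Wigderson (see~\cite{GG15}) derived the first lemma from Hall's
theorem. Svensson and Tarnawski~\cite{ST17} extended the method to general graphs, with size
$n^{O(\log^2 n)}$ and depth~$O(\log^3 n)$.

Recently, Chatterjee, Ghosh, Gurjar, Raj, and Thierauf~\cite{CGG26} showed that bipartite matching
is in~$\NC$. Their size bound is polynomial, and we do not reprove it. Kopparty and
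Saraf~\cite{KS26} gave a short version of their decision criterion, based on Hall's theorem,
Wronskians, and a subspace design inequality. The criterion does not produce a matching. For that,
\cite{CGG26} need a further extension to weighted matching. For the full theorem of~\cite{FGT16},
that is, decision and search in depth~$O(\log^2 n)$, the simplest earlier proof we know is the
original one with the argument of Rao, Shpilka, and Wigderson.

In Section~\ref{sec:bip} we prove this theorem without either structural lemma. The polytope,
Hall's theorem, the subgraphs, and the count of cycles all disappear, and the isolation argument
takes less than a page. Moreover, all determinants are over one prime field of polynomial size,
so the circuit never handles integers of quasi-polynomial length.

In Section~\ref{sec:general}, which is not needed for the bipartite theorem, we show that the
simpler argument also reaches further: $\PM$ and $\SPM$ are in~$\QNC^2$ for all graphs. We are not
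aware of an earlier proof of this bound.

The idea is as follows. Call a path good if its odd-numbered edges lie in one minimum weight perfect
matching and its even-numbered edges lie in one as well. An exchange between two matchings
shows that the alternating weight of a good path depends only on its ends. Suppose that good
paths of length at most~$\ell$ are determined by their ends. Then those of length at most~$2\ell$
are determined by their ends and their midpoint, so there are at most~$n^3$ of them. We break ties
with a new weight function that tells these paths apart. Among those with the same ends, at most
one stays good. After $\log n$ rounds all good paths are determined by their ends, and this rules out
a second minimum matching.

Several ingredients are borrowed. The $\log n$ rounds of tie-breaking with a doubling length are
from~\cite{FGT16}. Our exchange is a two-matching version of the argument of Rao, Shpilka, and
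Wigderson, who modify the sum of all minimum matchings and decompose it again. Hashing paths of
doubling length is known from directed reachability~\cite{KT16,vMP19}, and the hash function is
that of Klivans and Spielman~\cite{KS01}. What we add is the choice of good paths as the object of
the induction. A path is never required to lie in a subgraph or to close up to a cycle, so two
matchings at a time suffice.


\section{Preliminaries}

\subsection{Graphs, Weights, and Circuits}

Graphs are simple and have vertex set $V=\{1,\dots,n\}$, with $n\ge 2$ even, and edge set~$E$.
A bipartite graph comes with its sides $L$ and~$R$, and we may assume $|L|=|R|$. We number the
pairs of vertices by distinct integers from $\{1,\dots,n^2\}$ and write~$e$ both for an edge and for
its number. A set or multiset of edges is identified with its vector of multiplicities in~$\Z^E$.
Throughout, $k=\lceil\log_2 n\rceil$.

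Our weights are vectors. A \emph{weight function} is a map $w\colon E\to\Z^i$, extended by
$w(z)=\sum_e z_e\,w(e)$. Weights are compared lexicographically, and inequalities in this order can be
added. A perfect matching of least weight is \emph{$w$-minimum}, and $w$ is \emph{isolating} if there is
exactly one. For $i=0$ all perfect matchings are minimum. Appending a coordinate to~$w$ only breaks
ties: a matching that is minimum afterwards was minimum before.

Circuits have fan-in two. The class $\QNC^2$ consists of the problems with circuits of
quasi-polynomial size and depth~$O(\log^2 n)$ whose connections can be computed in poly-logarithmic
time~\cite{Bar92}. We use the standard facts that logspace functions and determinants of integer
matrices are in~$\NC^2$, under this notion of uniformity~\cite{Ber84,Coo85,Ruz81}.

\subsection{Finding an Isolated Matching}
\label{sec:find}

We use the method of~\cite{MVV87}, with coefficients extracted by a character sum.
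Let $G$ be bipartite, let $w\colon E\to\{0,\dots,p-1\}^k$, and let $q>np$ be a prime. For
$y\in(\F_q^*)^k$ and $a\in\Z^k$, write $y^a=y_1^{a_1}\cdots y_k^{a_k}$. For an edge~$e$, let $A_e(y)$ be
the $L\times R$ matrix with entry~$y^{w(f)}$ at each edge~$f$ that is equal to~$e$ or disjoint
from~$e$, and zero elsewhere. For $s\in\{0,\dots,np-1\}^k$, define
\begin{equation}\label{eq:candidate}
M(w,s)=\Bigl\{\,e\in E \;\Bigm|\; \sum_{y\in(\F_q^*)^k} y^{-s}\det A_e(y)\neq 0 \text{ in } \F_q\,\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:find}
If exactly one perfect matching has weight~$s$, then this matching is~$M(w,s)$.
\end{lemma}

\begin{proof}
We have $\det A_e(y)=\sum_{M\ni e}\sgn(M)\,y^{w(M)}$, summed over perfect matchings. Each coordinate
of $w(M)-s$ has absolute value less than~$q-1$. The sum $\sum_{x\in\F_q^*}x^a$ is~$-1$ for $a=0$ and
is~$0$ for $0<|a|<q-1$. So the sum in~\eqref{eq:candidate} is $(-1)^k\sum\sgn(M)$, taken over the
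perfect matchings of weight~$s$ that contain~$e$.
\end{proof}

\subsection{Hashing}

For a prime~$p$ and $\tau\in\{0,\dots,p-1\}$, let $h_\tau(e)=\tau^e\bmod p$. For a sequence
$t=(t_1,\dots,t_i)$ of such numbers, let
\[
w_t(e)=\bigl(h_{t_1}(e),\dots,h_{t_i}(e)\bigr).
\]

\begin{lemma}\label{lem:hash}
Let $Z\subseteq\{0,\pm1\}^E$ and $p>n^2|Z|^2$. Then some~$h_\tau$ takes distinct values on the vectors
in~$Z$.
\end{lemma}

\begin{proof}
For $z\neq z'$ in~$Z$, the polynomial $\sum_e(z_e-z'_e)X^e$ is nonzero over~$\F_p$ and has at
most~$n^2$ roots. Choose a~$\tau$ that is a root of none of these polynomials.
\end{proof}


\section{Isolation by Alternating Paths}
\label{sec:bip}

This section proves the theorem of Fenner, Gurjar, and Thierauf.

\begin{theorem}\label{thm:bip}
On bipartite graphs, $\PM$ and $\SPM$ have uniform circuits of size~$n^{O(\log n)}$ and
depth~$O(\log^2 n)$. Thus both are in~$\QNC^2$.
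\end{theorem}

Let $p$ be the least prime above~$n^8$. Until Section~\ref{sec:circuit}, $G$ is a bipartite graph that
has a perfect matching.

\subsection{Good Paths}

A path has a direction, repeats no vertex, and may have length zero. For a path~$P$, let $P^+$ be the
set of edges it traverses from~$L$ to~$R$, and $P^-$ the set of those it traverses from~$R$ to~$L$.
Call $P$ \emph{$w$-good} if each of $P^+$ and~$P^-$ is contained in some $w$-minimum matching.
Subpaths of good paths are good.

\begin{lemma}\label{lem:exchange}
If $P$ and $Q$ are $w$-good paths from~$u$ to~$v$, then $w(P^+-P^-)=w(Q^+-Q^-)$.
\end{lemma}

\begin{proof}
Take minimum matchings $M\supseteq P^+$ and $N\supseteq Q^-$. In the multigraph $M+N$, replace the
edges $P^++Q^-$ by $P^-+Q^+$, and call the result~$H$. The edges removed and the edges added are the
alternate steps of a closed walk, namely $P$ followed by~$Q$ backwards. Hence all degrees remain~$2$.

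So $H$ is a disjoint union of even cycles, where a double edge counts as a cycle, and it splits into
two perfect matchings of~$G$. Therefore $w(H)\ge w(M)+w(N)$, which says
$w(P^-+Q^+)\ge w(P^++Q^-)$. Interchanging $P$ and~$Q$ gives the opposite inequality.
\end{proof}

\subsection{Doubling the Length}

\begin{lemma}\label{lem:double}
For every $i\ge0$ there is a $t\in\{0,\dots,p-1\}^i$ such that, for all $u,v\in V$, at most one
$w_t$-good path of length $\le 2^i$ leads from~$u$ to~$v$.
\end{lemma}

\begin{proof}
For $i=0$ this holds because $G$ is simple. Suppose that $t$ works for~$i$. A $w_t$-good path~$P$ of
length $\le2^{i+1}$ consists of two $w_t$-good paths of length $\le 2^i$. Hence it is determined by
three vertices, and there are at most~$n^3$ such paths. By Lemma~\ref{lem:hash}, some~$h_\tau$ is
injective on the set of their vectors $P^+-P^-$.

Let $t'=(t,\tau)$, and let $P$ and~$Q$ be $w_{t'}$-good paths of length $\le 2^{i+1}$ from~$u$ to~$v$.
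They are also $w_t$-good. The last coordinate in Lemma~\ref{lem:exchange} gives
$h_\tau(P^+-P^-)=h_\tau(Q^+-Q^-)$. So $P$ and~$Q$ have the same edges, and $P=Q$.
\end{proof}

\begin{corollary}\label{cor:isolate}
For some $t\in\{0,\dots,p-1\}^k$, the weight function~$w_t$ is isolating.
\end{corollary}

\begin{proof}
Take $t$ from Lemma~\ref{lem:double} with $i=k$. If $M\ne N$ were both $w_t$-minimum, there would be a
cycle whose edges alternate between $M$ and~$N$. The two ways around it from one vertex to another
would be distinct good paths of length less than $n\le 2^k$.
\end{proof}

The functions~$w_t$ do not depend on~$G$. Reading their coordinates as digits in base~$np$ preserves
the order of the perfect matchings. So we also recover the isolation result of~\cite{FGT16}, with
$n^{O(\log n)}$ integer weight functions of $O(\log^2 n)$ bits.

\subsection{The Circuit}
\label{sec:circuit}

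Let $q$ be the least prime above~$np$. By Bertrand's postulate, $q=O(n^9)$. The circuit computes
$M(w_t,s)$ for all $t\in\{0,\dots,p-1\}^k$ and $s\in\{0,\dots,np-1\}^k$. It outputs the first of these
sets that is a perfect matching, and rejects if there is none. If $G$ has a perfect matching, then one
is found, by Corollary~\ref{cor:isolate} and Lemma~\ref{lem:find}. Otherwise the circuit rejects.

It remains to bound the size and depth. The summands in~\eqref{eq:candidate} are indexed by tuples
$(t,s,e,y)$ of $O(\log^2 n)$ bits, so there are $n^{O(\log n)}$ of them. Each is an $\NC^2$-function
of~$G$ and its index. Indeed, $p$, $q$, $y^{-s}$, and the matrix entries have $O(\log n)$ bits and are
computable in logspace, and the determinant can be taken over~$\Z$ and then reduced modulo~$q$.

We add the summands as integers by a carry-save tree of depth~$O(\log^2 n)$ and reduce modulo~$q$ once
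at the end. Testing whether an edge set is a perfect matching takes depth~$O(\log n)$. A binary tree of
depth~$O(\log^2 n)$ selects the first set that passes. The circuit is uniform, since it consists of
copies of uniform $\NC^2$-circuits, indexed by bit strings and joined by complete trees. (A copy whose
index is out of range outputs zero.) This proves Theorem~\ref{thm:bip}.


\section{Extension to General Graphs}
\label{sec:general}

\begin{theorem}\label{thm:general}
The bounds of Theorem~\ref{thm:bip} hold for all graphs.
\end{theorem}

Let $G$ be any graph with a perfect matching. Lemma~\ref{lem:exchange} has no direct analogue, because
$H$ may contain odd cycles. As in~\cite{ST17}, we keep a laminar family of odd sets that grows with the
rounds. The gain over~\cite{ST17} comes from the viewpoint of Section~\ref{sec:bip}. We only ever split
parts of the symmetric difference of two minimum matchings, and these meet each relevant cut at most
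twice.

\subsection{Tight Sets}

For $S\subseteq V$, let $E[S]$ be the set of edges with both ends in~$S$, and $\delta(S)$ the set of
those with exactly one. Write $z(D)=\sum_{e\in D}z_e$. Edmonds' theorem~\cite{Edm65} states that
$x\in\R^E$ is a convex combination of perfect matchings if and only if $x\ge0$, $x(\delta(v))=1$ for all
vertices~$v$, and $x(\delta(S))\ge1$ for all sets~$S$ of odd size.

Fix a weight function~$w$. An odd set~$S$ is \emph{tight} if every minimum matching has exactly one edge
in~$\delta(S)$. Two sets \emph{cross} if they are neither disjoint nor nested, and a family is
\emph{laminar} if no two members cross. Fix an inclusion-maximal laminar family~$\cL$ of tight sets.
It contains all singletons and has fewer than $2n$ members. The \emph{signature} of $z\in\Z^E$ is the
vector $(z(\delta(S)))_{S\in\cL}$. The next lemma is standard (see~\cite{ST17}), and we include its proof.

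\begin{lemma}\label{lem:face}
If $z$ has signature zero and is supported on edges of minimum matchings, then $w(z)=0$.
\end{lemma}

\begin{proof}
We first show that $z(\delta(T))=0$ for every tight~$T$, by induction on the number of members of~$\cL$
that cross~$T$. If there is none, then $T\in\cL$. Otherwise let $S\in\cL$ cross~$T$. One of the pairs
$\{S\cap T,S\cup T\}$ and $\{S\setminus T,T\setminus S\}$ consists of odd sets; call them $A$ and~$B$.
As vectors, $\delta(A)+\delta(B)\le\delta(S)+\delta(T)$. Every perfect matching meets both $\delta(A)$
and~$\delta(B)$. Hence $A$ and~$B$ are tight, and equality holds on the edges of minimum matchings.

A set that crosses neither $S$ nor~$T$ either contains $S\cup T$, or lies inside or outside each of
$S$ and~$T$. So it crosses neither $A$ nor~$B$. The set~$S$ does not cross them either. Thus the induction
hypothesis applies to $A$ and~$B$, and $z(\delta(T))=z(\delta(A))+z(\delta(B))-z(\delta(S))=0$.

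Now let $x$ be the average of the minimum matchings. It is positive on the support of~$z$, and
$x(\delta(T))>1$ for every odd~$T$ that is not tight. By Edmonds' theorem, $x\pm\varepsilon z$ are convex
combinations of perfect matchings for small $\varepsilon>0$. Both have weight at least~$w(x)$, so $w(z)=0$.
\end{proof}

\subsection{Pieces of Cycles}

Let $M,N$ be minimum matchings and let $C$ be the edge set of a cycle in $M\symdiff N$. For
$I\subseteq C$, put $z_I=(I\cap M)-(I\cap N)$. For $S\in\cL$, the cycle either avoids~$\delta(S)$ or meets
it in one edge of~$M$ and one of~$N$. Hence $C\cap E[S]$ is empty, all of~$C$, or a path of even length.
In each case $z_C(E[S])=0$.

A \emph{parse tree} of~$C$ is a binary tree of edge sets with the following properties. The root is~$C$,
all other nodes are paths, and the leaves are single edges. Each inner node is the disjoint union of its
two children. Every nonempty set $C\cap E[S]$ with $S\in\cL$ is a node.

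Such a tree exists. The sets $C\cap E[S]$ form a laminar family. Cut~$C$ open at an end of a maximal path
in this family, or anywhere if it has no path. The sets become intervals of a linear order. Add $C$ and
the single edges, and merge adjacent siblings until the tree is binary.

A \emph{piece} for $(w,\cL)$ is a vector $z_{I\setminus J}$, where $I$ is a node of a parse tree and
$J\subseteq I$ is a node or is empty. Here $M$, $N$, $C$, and the tree are arbitrary. The \emph{size} of
the piece is~$|I\setminus J|$. Put $K=(9n^3)^2$.

\begin{lemma}\label{lem:signatures}
The pieces have at most $K$ different signatures.
\end{lemma}

\begin{proof}
We use the identity $z(\delta(S))=\sum_{v\in S}z(\delta(v))-2z(E[S])$. It shows that $z_C$ has signature
zero. Any other node~$I$ is a path, and $z_I(\delta(v))$ is~$\pm1$ at its two ends and zero elsewhere.

Let $S\in\cL$. If $I\subseteq E[S]$, then $z_I(E[S])=z_I(E)$, which is half the sum of the signs at the
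ends. Otherwise $C\cap E[S]$ is disjoint from~$I$ or contained in~$I$, and $z_I(E[S])=0$. The sets~$S$ of
the first kind form a chain, which is empty or determined by its smallest member. So the signature
of~$z_I$ is determined by two signed vertices and at most one member of~$\cL$. Including zero, this leaves
at most $(2n)^2\cdot2n+1\le 9n^3$ possibilities. Finally, $z_{I\setminus J}=z_I-z_J$.
\end{proof}

Cutting a path at its midpoint is replaced by the classical way of balancing a tree (see~\cite{Bre74}).

\begin{lemma}\label{lem:split}
For $\ell\ge1$, a piece of size $\le2\ell$ is a sum of five pieces of size $\le\ell$, some of which may be
zero.
\end{lemma}

\begin{proof}
We may assume $|I\setminus J|>\ell$. If $J$ is empty, take a minimal node $X\subseteq I$ with $|X|>\ell$.
Then $I\setminus X$ and the two children of~$X$ give three pieces of size $\le\ell$.

Otherwise take a minimal node~$X$ with $J\subseteq X\subseteq I$ and $|X\setminus J|>\ell$. Let
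$X'\supseteq J$ and~$X''$ be its children. Then $I\setminus X$ and $X'\setminus J$ have size $\le\ell$,
and $X''$ splits into at most three pieces by the first case.
\end{proof}

\subsection{Doubling the Size}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $p$ now be the least prime above $n^2K^{10}$. For $i=0,\dots,k$, we choose $t\in\{0,\dots,p-1\}^i$ and
a maximal laminar family~$\cL$ of tight sets for~$w_t$, such that there are at most~$K$ pieces of size
$\le2^i$. For $i\ge1$, these pieces will have distinct signatures. For $i=0$ any such family will do,
since $2|E|+1\le K$.

Given $t$ and~$\cL$ for~$i$, Lemma~\ref{lem:split} shows that there are at most~$K^5$ pieces of size
$\le2^{i+1}$. By Lemma~\ref{lem:hash}, some~$h_\tau$ is injective on them. Let $t'=(t,\tau)$. The members
of~$\cL$ remain tight for~$w_{t'}$, so we can extend~$\cL$ to a maximal laminar family~$\cL'$ of tight sets.
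Every parse tree for $(w_{t'},\cL')$ is one for $(w_t,\cL)$, so every new piece is an old piece. Two new
pieces of size $\le2^{i+1}$ with the same signature have the same value under~$h_\tau$, by
Lemma~\ref{lem:face} applied to their difference. Hence they are equal. By Lemma~\ref{lem:signatures},
at most~$K$ pieces of size $\le 2^{i+1}$ remain.

For $i=k$ the function~$w_t$ is isolating. Otherwise two minimum matchings would give a cycle~$C$, and $z_C$
and~$0$ would be distinct pieces of size $\le n$ with signature zero.

In Section~\ref{sec:find}, replace $A_e(y)$ by the skew-symmetric $V\times V$ matrix that has the prescribed
entries above the diagonal, and replace the determinant by the Pfaffian. This is again a sum of terms
$\pm y^{w(M)}$, one for each perfect matching $M\ni e$, so Lemma~\ref{lem:find} holds as before. Pfaffians of
integer matrices are computable in~$\NC^2$~\cite{MSV04}, and $p$ and~$q$ are still polynomial in~$n$. Thus
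the circuit of Section~\ref{sec:circuit} has the stated size and depth.
\end{proof}


\section*{Discussion}

In both proofs, the size is quasi-polynomial only because the weights have $\log n$ coordinates, one for each
doubling. An explicit polynomial-size family with constantly many coordinates and polynomially bounded
entries would put $\SPM$ in~$\NC^2$ by the same circuit. We do not know such a family, even for bipartite
graphs. It would also be interesting to know whether parse trees can be combined with the method
of~\cite{CGG26} to reach polynomial size for general graphs.


\end{document}
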